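\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\WF}{\mathrm{WF}^{\mathrm{geo}}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bbe}{\boldsymbol\beta}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cind}{c-Ind}

\title{Universality of wave front sets for $p$-adic symplectic groups}
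\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the geometric wave front sets of supercuspidal representations of symplectic groups, over any fixed $p$-adic field with $p$ odd, are essentially arbitrary: after a translation, every antichain of partitions is the set of members with the most parts of such a wave front set.
We also show that computing the wave front set of an epipelagic representation, or only its Gelfand--Kirillov dimension, is NP-hard under randomised reductions.
Finally, we disprove Okada's singleton conjecture in depth $0$. There the wave front set can contain orbits of different dimensions, and its size is not polynomially bounded in the rank.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $k=\mathbb F_q$, and let $G$ be the group of $F$-points of a connected reductive group. Identify its Lie algebra $\fg$ with $\fg^*$ by an invariant form.
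By theorems of Howe \cite{Howe} and Harish-Chandra \cite[Theorem 16.2]{HC}, the character of an irreducible smooth representation $\pi$ of $G$ satisfies
\begin{equation}\label{eq:lce}
\Theta_\pi(f)=\sum_{\cO}c_{\cO}(\pi)\,\mu_{\cO}(\FT(f\circ\exp))
\end{equation}
whenever $f$ is supported close enough to $1$.
The sum is over the nilpotent $G$-orbits in $\fg$, and $\mu_\cO$ is the invariant measure on $\cO$.
The \emph{geometric wave front set} $\WF(\pi)$ is the set of maximal elements among the geometric orbits that contain some $\cO$ with $c_\cO(\pi)\ne0$.
Half the largest dimension of these orbits is the Gelfand--Kirillov dimension of $\pi$.

The two basic questions about $\WF(\pi)$ are which sets can occur, and how to read off the set from the data defining $\pi$.
M\oe glin and Waldspurger \cite{MW} answered both for $\GL_n$, where $\WF(\pi)$ is a single orbit. It was long expected to be a single orbit for every group.
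For large $p$ this is known for several classes of unipotent representations \cite{Wal,CMO2} and for all supercuspidal representations of depth $0$ \cite{AGS,CMO1}. Okada \cite{Oka} conjectured a stronger statement for all irreducible representations of depth $0$.
In positive depth, Tsai \cite{Ts24,Ts23} found representations of unitary groups whose wave front sets contain two orbits. In both of his examples the two orbits have the same dimension.

For the second question, Ciubotaru and Okada \cite{CO} reduced the computation in positive depth, for large $p$, to that of rational asymptotic cones in cyclically graded Lie algebras over $k$.
In the ungraded case they described the top of the cone by Lusztig--Spaltenstein induction. From this they obtained a closed formula, with a single orbit as its value, for certain unramified toral supercuspidal representations.
The graded case was left open, and it is also the geometric difficulty in the algorithm of \cite{Ts23}.

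In this paper we show that both questions have a negative answer as soon as there is a grading.
We consider representations attached to one regular semisimple element of a $\mathbb Z/2$-graded Lie algebra. Every configuration of orbits appears in their wave front sets, and these sets are computationally intractable.

\subsection{Statement of main results}
From now on $p$ is odd and $G=\Sp_{2n}(F)$.
We identify a geometric nilpotent orbit with its Jordan type, so that the closure order is the dominance order on partitions.

\begin{definition}\label{def:datum}
A \emph{datum of degree $n\ge1$} is a pair $(P,\theta)$ in $k[u]$ such that $P$ is monic and squarefree of degree $n$, $P(0)\neq0$, and $\theta$ is prime to $P$.
\end{definition}

In section \ref{sec:epi} we attach to a datum a finite non-empty set $\Pi(P,\theta)$ of irreducible supercuspidal representations of $\Sp_{2n}(F)$. They have depth $1/2$ and are epipelagic in the sense of Reeder and Yu \cite{RY}.

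By definition a wave front set is an antichain, that is, its members are pairwise incomparable. Our main theorem says that every antichain occurs.

\begin{theorem}[Section \ref{sec:main}]\label{thm:A}
Let $m\ge1$ and $r\ge3$.
There exist an integer $n$, a partition $\Lambda$ of $n-m$ with $r$ parts, and partitions $\kappa^2,\dots,\kappa^{r-1}$ of $2n$, where $\kappa^j$ has $j$ parts, with the following property.

For every non-empty antichain $\mathcal A$ of partitions of $m$ with at most $r$ parts, there is a datum $(P,\theta)$ of degree $n$ such that every $\pi\in\Pi(P,\theta)$ satisfies
$$\WF(\pi)=\{2(\Lambda+\lambda):\lambda\in\mathcal A\}\ \cup\ \{\kappa^2,\dots,\kappa^{r-1}\}.$$
One can take $n\le c\,(\log q)^{r-1}$, where $c$ depends only on $m$ and $r$.
\end{theorem}

Thus the members of $\WF(\pi)$ with $r$ parts form an exact copy of $\mathcal A$, and the other $r-2$ members do not depend on $\mathcal A$.
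For instance, $\mathcal A=\{(5N+j,5N-3j,2j):0\le j\le N\}$ gives $N+1$ maximal orbits of pairwise different dimensions.

The bound on $n$ shows that this is not an effect of small residue characteristic. For $F=\mathbb Q_p$ and $p\to\infty$, the prime $p$ exceeds any fixed polynomial in $n$.
Some growth of $n$ with $q$ is unavoidable for these representations, see remark \ref{rem:threshold}.

Our second theorem concerns formulas.
For an affine subspace $C\subset\mathbb F_2^N$, let $\wt(C)$ be the least number of non-zero coordinates of an element of $C$.
Deciding whether $\wt(C)$ is at most a given integer is NP-complete \cite{BMT}.

\begin{theorem}[Section \ref{sec:codes}]\label{thm:B}
Fix $F$.
There is a randomised algorithm, running in expected polynomial time, which takes an affine subspace $C\subset\mathbb F_2^N\setminus\{0\}$ and returns an integer $a\ge1$ and a datum $(P,\theta)$, of degree $n$ say, such that with probability at least $8/9$
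$$\WF(\pi)=\{(2n-2a\wt(C),\,2a\wt(C))\}\quad\text{for all }\pi\in\Pi(P,\theta).$$

Hence, unless $\mathrm{NP}\subset\mathrm{BPP}$, neither the wave front set nor the Gelfand--Kirillov dimension can be computed from $(P,\theta)$ in polynomial time. This holds even for the data whose wave front set is a single orbit.
\end{theorem}

Our last theorem is about depth $0$. Here the rank does not depend on $q$.

\begin{theorem}[Section \ref{sec:examples}]\label{thm:C}
In each of the following cases, for every $F$ with $p$ large enough in terms of $n$ and the ramification index of $F/\mathbb Q_p$, the group $\Sp_{2n}(F)$ has an irreducible representation $\pi$ of depth $0$ with the stated property.
\begin{enumerate}
\item For $n=6$: $\WF(\pi)=\{(6,6),(8,2,2)\}$.
\item For $t\ge1$ and $n=t(t+3)/2+4$: $\WF(\pi)$ consists of two orbits whose dimensions differ by $2t-2$.
\item For $N\geq1$ and a certain $n=O(N^3)$ independent of $F$: $\WF(\pi)$ consists of $2^N$ orbits.
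\end{enumerate}
\end{theorem}

Okada's conjecture \cite[Introduction]{Oka} is that the canonical unramified wave front set of an irreducible representation of depth $0$ is a singleton. This would force $\WF(\pi)$ to be a singleton \cite[Theorem 2.37]{Oka}, so the conjecture is false.

Theorems \ref{thm:A} and \ref{thm:B} rest on theorem \ref{thm:ladder}. It bounds $\WF(\pi)$ on both sides in terms of \emph{ladders}, which are sequences of polynomials over $k$ linked by quadratic residue conditions.
We then use Weil's bound to build data whose ladders of small degree are prescribed.
Theorem \ref{thm:C} is independent of this, and comes from one-dimensional modules over affine Hecke algebras.

Several ideas come from earlier work.
That rational points over $k$ can break the singleton property for epipelagic representations of depth $1/2$ is the insight of \cite{Ts24}, and the test function argument in proposition \ref{prop:cone} is adapted from that paper.
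Some of the representations $\Pi(P,\theta)$ with $n=2$ are studied in \cite{Ts25}, which also announces work of Lo and Tsai on a counterexample of this kind for split groups of higher rank.
Ladders are a finite field version of the classical link between continued fractions and Jacobi matrices. Producing a partition one part at a time is in the spirit of the consecutive descents of Jiang, Liu and Zhang \cite{JLZ}.
Theorem \ref{thm:C}.(1) is modelled on Tsai's element of $\mathfrak u_6$ whose wave front set contains $(3,3)$ and $(4,1,1)$ \cite{Ts23}.

\medskip

\noindent{\bf Notation.}
Let $\fo$ be the ring of integers of $F$, with maximal ideal $\fp=\varpi\fo$.
Let $\psi$ be a character of $F$ that is trivial on $\fp$ but not on $\fo$.
We use the trace form on $\fg$, and put $\FT(\varphi)(Z)=\int_\fg\varphi(Y)\psi(\tr ZY)\,dY$.
The Moy--Prasad filtrations are $G_{x,s}$ and $\fg_{x,s}$, and we put $\underline G_x=G_{x,0}/G_{x,0^+}$ and $\underline\fg_{x,s}=\fg_{x,s}/\fg_{x,s^+}$.

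A nilpotent element $e$ is always taken together with an $\mathfrak{sl}_2$-triple. The triple grades $\fg$ and the standard representation, with $e$ in weight $2$. We write $\fg(\le0)$ for the sum of the weight spaces of non-positive weight.

Sums and multiples of partitions are taken part by part, and $\cup$ denotes the union of parts.
If $\lambda$ is a partition of $n$, then by \cite[\S6.1]{CM} the orbit $2\lambda$ has dimension
\begin{equation}\label{eq:dim}
2n^2+n-\sum_i(2i-1)\lambda_i .
\end{equation}

\section{Preliminaries}\label{sec:prelim}

A \emph{prime} is a monic irreducible polynomial in $k[u]$.
For a prime $z$, let $\chi_z(f)\in\{0,\pm1\}$ be the quadratic residue symbol of $f$ modulo $z$.

\begin{definition}\label{def:test}
$\hphantom{ }$
\begin{enumerate}
\item Let $\mathcal S\subset k(u)^\times$ be the subgroup generated by $k^\times$, $u$ and the squares. Write $f\sim g$ if $f/g\in\mathcal S$.
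\item A prime $z$ is \emph{neutral} if $\deg z$ is even and $\chi_z(u)=1$. In this case $\chi_z(g)=1$ for every $g\in\mathcal S$ that is a unit at $z$.
\item Non-zero polynomials $Q_1,\dots,Q_s$ are \emph{independent} if their images in the $\mathbb F_2$-vector space $k(u)^\times/\mathcal S$ are linearly independent. An \emph{odd product} is a product $\prod_{i\in I}Q_i$ with $|I|$ odd.
\item Let $Q_1,\dots,Q_s$ be independent and $D\ge1$. A \emph{test set} for $(Q_1,\dots,Q_s;D)$ is a finite set $Z$ of neutral primes such that
\begin{enumerate}
\item $\chi_z(Q_i)=-1$ for all $z\in Z$ and all $i$;
\item if $f\ne0$, $\deg f\le D$ and $\chi_z(f)\ne1$ for all $z\in Z$, then $f\sim Q$ for some odd product $Q$.
\end{enumerate}
\end{enumerate}
\end{definition}

We will often use the following remark. If $f\sim Q$ are polynomials, and $Q$ is squarefree and prime to $u$, then $Q$ divides $f$.

\begin{lemma}\label{lem:test}
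Let $Q_1,\dots,Q_s$ be independent, let $B$ be a non-zero multiple of $uQ_1\cdots Q_s$, and let $D\geq1$. Let $\ell$ be an even integer with
\begin{equation}\label{eq:ell}
q^{\ell/2}\ge2^{s+6}(D+\deg B).
\end{equation}
Let $\mathcal Z$ be the set of neutral primes $z\nmid B$ of degree $\ell$ with $\chi_z(Q_i)=-1$ for all $i$.

Then $\mathcal Z\neq\emptyset$, and $\lceil2(D+3)\log_2q\rceil$ independent uniform samples from $\mathcal Z$ form a test set for $(Q_1,\dots,Q_s;D)$ with probability at least $8/9$.
\end{lemma}

\begin{proof}
Put $E=D+\deg B$ and $T=2^{-s-4}q^\ell$. Let $\chi$ be the quadratic character of $\mathbb F_{q^\ell}$, and let $f\ne0$ have degree at most $D$.
Let $(g_1,\dots,g_h)$ be either $(u,Q_1,\dots,Q_s)$ or, when $Q_1,\dots,Q_s,f$ are independent, $(u,Q_1,\dots,Q_s,f)$.
No product of a non-empty subfamily of the $g_i$ is a square in $\bar k[u]$.
So for any signs $\epsilon_i$, Weil's bound \cite[Theorem 5.41]{LN} gives
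\begin{equation}\label{eq:weil}
\Bigl|\sum_{\xi\in\mathbb F_{q^\ell}}\prod_{i=1}^h\frac{1+\epsilon_i\chi(g_i(\xi))}2-2^{-h}q^\ell\Bigr|\le Eq^{\ell/2}.
\end{equation}
Each summand lies in $[0,1]$.
Discard the roots of $Bf$ and the elements of degree less than $\ell$ over $k$. There are at most $E+2q^{\ell/2}$ of these.
The remaining sum is $\ell$ times the number of primes $z\nmid Bf$ of degree $\ell$ with $\chi_z(g_i)=\epsilon_i$ for all $i$.
It differs from $2^{-h}q^\ell$ by at most $4Eq^{\ell/2}\le T$.
Taking $f=1$, we obtain $7T\le\ell|\mathcal Z|\le9T$.

Now suppose that $f$ is not equivalent to an odd product.
If $Q_1,\dots,Q_s,f$ are independent, the estimate with $h=s+2$ gives at least $3T/\ell$ primes $z\in\mathcal Z$ with $\chi_z(f)=1$.
Otherwise $f$ is equivalent to a product of an even number of the $Q_i$. Then $\chi_z(f)=1$ for every $z\in\mathcal Z$ not dividing $f$, and there are at least $7T/\ell$ of these.

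In both cases $\chi_z(f)=1$ for at least a third of the $z\in\mathcal Z$.
The probability that no sample has this property is at most $(4/9)^{(D+3)\log_2q}\le q^{-D-3}$.
There are fewer than $q^{D+1}$ polynomials $f$ to consider, and $q^{-2}\le1/9$.
\end{proof}

We also need a standard effective form of Dirichlet's theorem.

\begin{lemma}\label{lem:dirichlet}
Let $M\in k[u]$ have degree $b\ge1$, and let $d\ge6b$.
Among the $q^{d-b}$ monic polynomials of degree $d$ in a given invertible class modulo $M$, at least $q^{d-b}/(2d)$ are prime.
\end{lemma}

\begin{proof}
The $L$-function of a non-trivial character modulo $M$ has at most $b-1$ inverse roots, each of absolute value at most $q^{1/2}$ \cite[Chapter 4]{Ros}.
By orthogonality, the sum of the von Mangoldt function over these polynomials is at least $q^{d-b}-bq^{d/2}$.
Proper prime powers contribute at most $2q^{d/2}$.
Finally $q^{d/2-b}\ge9^b\ge2(b+2)$.
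\end{proof}

\section{Epipelagic representations and asymptotic cones}\label{sec:epi}

\subsection{The representations attached to a datum}
Fix a datum $(P,\theta)$ of degree $n$, a monic lift $\tilde P\in\fo[u]$ of $P$, and a lift $\tilde\theta$ of $\theta$. Our results hold for all choices of lifts.
Put $R=\fo[u]/(\tilde P)$ and $K=F[u]/(\tilde P)$. The elements $u$ and $\tilde\theta$ are units of $R$.
For $a\in K$, let $\res(a)$ be the coefficient of $u^{n-1}$ in the representative of $a$ of degree less than $n$.
The pairing $\res(ab)$ is perfect on $R$. For a polynomial $a$ of degree less than $n$ we have
\begin{equation}\label{eq:res}
\sum_{j\ge0}\res(u^ja)\,u^{-j-1}=a/\tilde P\quad\text{in }F[[u^{-1}]].
\end{equation}

Define a symplectic space $V=K\oplus K$ and an operator $X$ on it by
$$\langle(a,b),(a',b')\rangle=\res\bigl(\tilde\theta(ba'-ab')\bigr),\qquad X(a,b)=(\varpi ub,a).$$
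Take $G=\Sp(V)$. Then $X^2=\varpi u$, and $X\in\fg$ because the form
\begin{equation}\label{eq:Xform}
\langle X(a,b),(a',b')\rangle=\res\bigl(\tilde\theta(aa'-\varpi ubb')\bigr)
\end{equation}
is symmetric.
The lattices $L_i=X^i(R\oplus R)$ satisfy
\begin{equation}\label{eq:lattices}
L_{i+2}=\varpi L_i,\qquad\langle L_{i+2j},L_i\rangle\subset\fp^{i+j}.
\end{equation}
The lattice $L_0$ is self-dual, and $L_1/L_2$ is Lagrangian in $L_0/L_2$.
So this chain defines a point $x$ of the building, the barycentre of the facet of a Siegel parahoric subgroup, with
$$\fg_{x,j/2}=\{Y\in\fg:YL_i\subset L_{i+j}\text{ for all }i\}.$$
The annihilator of $\fg_{x,1/2}$ under $\psi(\tr YZ)$ is $\fg_{x,0}$.
Put $J=G_{x,1/2}$ and $\gamma=\varpi^{-1}X$. Define a character of $J/G_{x,1}$ by $\psi_\gamma(g)=\psi(\tr(\gamma(g-1)))$, and let $H$ be its stabiliser in $G_{x,0}$.

\begin{lemma}\label{lem:RY}
The group $H/J$ is a $2$-group.
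The representation $\cind_J^G\psi_\gamma$ is a finite direct sum of irreducible supercuspidal representations. Each of them has the form $\cind_H^G\rho$, where $\rho|_J$ is a multiple of $\psi_\gamma$.
\end{lemma}

\begin{proof}
We have $\underline G_x=\GL_n(k)$. The space $\underline\fg_{x,1/2}\cong\underline\fg_{x,-1/2}$ consists of pairs of symmetric matrices, with the action $g\cdot(B,C)=(gBg^T,g^{-T}Cg^{-1})$.
The image of $X$ lies in the closed subvariety defined by $\det(u-BC)=P$.

Suppose that $g\in\GL_n(\bar k)$ fixes a $\bar k$-point $(B,C)$ of this subvariety.
Then $g$ commutes with $BC$, which has distinct eigenvalues, so $g$ is a polynomial in $BC$. Hence $g^TC=Cg$.
Since $g^TCg=C$ and $C$ is invertible, $g^2=1$.
So every stabiliser on this subvariety is a finite $2$-group. All its orbits therefore have the same dimension, and are closed.

Thus the functional defined by $\gamma$ is stable, meaning that it has a closed orbit and a finite stabiliser. For stable functionals the remaining assertions are \cite[Proposition 2.4]{RY}.
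\end{proof}

\begin{definition}
Let $\Pi(P,\theta)$ be the set of irreducible summands of $\cind_J^G\psi_\gamma$, and let $\Omega$ be the open set $\Ad(G)(X+\fg_{x,1})$.
\end{definition}

\subsection{The wave front set}
For large $p$, statements like the following are contained in \cite{CO,Ts23}.
We need it for fixed $p$ and arbitrary $n$, so we give a direct proof.

\begin{proposition}\label{prop:cone}
Let $\pi\in\Pi(P,\theta)$.
Then $\WF(\pi)$ is the set of maximal Jordan types of nilpotent elements $e\in\fg$ such that $\Omega\cap(e+\fg(\le0))\ne\emptyset$.
\end{proposition}

\begin{proof}
Scaling does not change Jordan types, so we may replace $\Omega$ by $\Omega'=\varpi^{-1}\Omega=\Ad(G)(\gamma+\fg_{x,0})$.

The Cayley map $\mathsf c(Y)=(1+Y/2)(1-Y/2)^{-1}$ is a $G$-equivariant homeomorphism from the topologically nilpotent elements of $\fg$ to the topologically unipotent elements of $G$.
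It carries $\fg_{x,1/2}$ to $J$ and Haar measure to Haar measure. Also $\psi_\gamma(\mathsf c(Y))=\psi(\tr\gamma Y)$ for $Y\in\fg_{x,1/2}$.

Let $U\subset\fg$ be compact and open, and define $\varphi_s$ by $\FT(\varphi_s)=1_{\varpi^{-2s}U}$.
There are lattices $M'\subset M$, independent of $s$, such that $\varphi_s$ is a function on $\varpi^{2s}M/\varpi^{2s}M'$.
For large $s$ put $f_s=\varphi_s\circ\mathsf c^{-1}$.
Since $\mathsf c^{-1}(\exp Y)=Y+O(|Y|^2)$, we have $f_s\circ\exp=\varphi_s$ for large $s$.

Write $\pi=\cind_H^G\rho$. Then
$$\Theta_\pi(f_s)=\sum_{g\in H\backslash G}\int_Hf_s(g^{-1}yg)\tr\rho(y)\,dy.$$
By lemma \ref{lem:RY}, every topologically unipotent element of $H$ lies in $J$.
So the integral is a fixed positive multiple of $\int_{\fg_{x,1/2}}\varphi_s(g^{-1}Yg)\psi(\tr\gamma Y)\,dY$.
By Fourier inversion and \eqref{eq:lce}, there is a constant $C>0$ such that for large $s$
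\begin{equation}\label{eq:positive}
C\sum_{g\in H\backslash G}\vol\bigl(g^{-1}(\gamma+\fg_{x,0})g\cap\varpi^{-2s}U\bigr)=\sum_\cO c_\cO(\pi)\,\mu_\cO(\varpi^{-2s}U).
\end{equation}
The left side is non-zero if and only if $\varpi^{2s}\Omega'$ meets $U$.
Since $\varpi^2\cO=\cO$, we have $\mu_\cO(\varpi^{-2s}U)\ne0$ if and only if $\cO$ meets $U$.

Let $e$ be nilpotent, and let $\phi$ be the cocharacter that defines its grading.
Suppose that $Y\in\Omega'\cap(e+\fg(\le0))$.
Then $\varpi^{2s}\Ad(\phi(\varpi^{-s}))Y\to e$ as $s\to\infty$.
By \eqref{eq:positive}, every neighbourhood of $e$ meets an orbit with non-zero coefficient.
So the Jordan type of $e$ is dominated by a member of $\WF(\pi)$.

Conversely, suppose that $e\in\cO$, where $c_\cO(\pi)\ne0$ and the Jordan type of $\cO$ lies in $\WF(\pi)$.
Then $e$ is not in the closure of any other orbit with non-zero coefficient.
As $[\fg,e]+\fg(\le0)=\fg$, the set $\Ad(G)(e+\fg(\le0))$ is a neighbourhood of $e$.
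Choose $U\ni e$ inside it, meeting no other orbit with non-zero coefficient.
By \eqref{eq:positive}, $\Omega'$ meets $\varpi^{-2s}e+\fg(\le0)$ for large $s$.
Conjugating by $\phi(\varpi^s)$ shows that $\Omega'$ meets $e+\fg(\le0)$.
\end{proof}

\section{Ladders}\label{sec:ladders}

\begin{definition}\label{def:ladder}
Let $(P,\theta)$ be a datum.
\begin{enumerate}
\item A \emph{weak ladder} is a sequence of non-zero polynomials $f_0=P,f_1,\dots,f_h$ in $k[u]$, with $f_h$ constant, which satisfies the following condition. Put $f_{-1}=\theta$. If $0\le j<h$ and $z$ is a neutral prime dividing $f_j$ exactly once, then $\chi_z(f_{j-1}f_{j+1})\ne-1$.
\item A \emph{strict ladder} is a sequence of monic polynomials $P_0=P,P_1,\dots,P_h=1$ in $k[u]$ which satisfies the following conditions. Put $P_{-1}=\theta$.
\begin{enumerate}
\item The integers $\nu_j=2(\deg P_{j-1}-\deg P_j)$, for $1\le j\le h$, satisfy $\nu_1\ge\dots\ge\nu_h>0$.
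\item For $0\le j<h$ there is a $c_j\in k^\times$ such that $c_jP_{j-1}P_{j+1}$ is the square of a unit modulo $P_j$.
\end{enumerate}
We call the partition $\nu$ of $2n$ the \emph{shape} of the ladder.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:ladder}
Let $\pi\in\Pi(P,\theta)$.
\begin{enumerate}
\item If $\mu=(\mu_1,\dots,\mu_h)\in\WF(\pi)$, then there is a weak ladder $f_0,\dots,f_h$ with $2\deg f_j\le\mu_{j+1}+\dots+\mu_h$ for all $j$.
\item The shape of any strict ladder is dominated by a member of $\WF(\pi)$.
\end{enumerate}
\end{theorem}

In the proof, $t$ is a variable and we embed $F(u)$ in $F(t)$ by $u=t^2/\varpi$.
For an element $Y$ of a symplectic Lie algebra and a vector $v$, we have $\langle Y^{2j}v,v\rangle=0$. Hence
\begin{equation}\label{eq:W}
W_{Y,v}:=\langle(t-Y)^{-1}v,v\rangle=\sum_{j\ge0}\varpi^{-j-1}\langle Y^{2j+1}v,v\rangle\,u^{-j-1}.
\end{equation}

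\subsection{The upper bound}

\begin{proof}[Proof of theorem \ref{thm:ladder}.(1)]
By proposition \ref{prop:cone}, there is an $e$ of type $\mu$ such that $\Omega$ meets $e+\fg(\le0)$.
Write $V=V_1\oplus\dots\oplus V_h$, where $V_i$ is an irreducible $\mathfrak{sl}_2$-module of dimension $\mu_i$.
We may assume that each $V_i$ of even dimension is orthogonal to all the others. We may also assume that those of odd dimension are isotropic and come in consecutive pairs $(V_i,V_{i+1})$, each pair being orthogonal to all the others.
Let $v_i\in V_i$ be a vector of lowest weight $1-\mu_i$.

For $Y\in e+\fg(\le0)$ put
$$W_{ij}(t)=\langle(t-Y)^{-1}v_i,v_j\rangle,\qquad\Delta_j(t)=\det(t-Y)\det(W_{ab})_{1\le a,b\le j}.$$
The product of $\det(t-Y)$ with any minor of $(W_{ij})$ is a polynomial. Indeed, up to sign it is the determinant of $t-Y$ bordered by the corresponding vectors and linear forms.
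We have $W_{ij}(-t)=W_{ji}(t)$ and $\det(t-Y)$ is even, so $\Delta_j\in F[u]$.
Comparing weights gives $\langle Y^av_i,v_j\rangle=0$ unless $2a+2\ge\mu_i+\mu_j$.
So $W_{ij}$ has degree at most $-(\mu_i+\mu_j)/2$ in $t$, and
\begin{equation}\label{eq:degree}
2\deg_u\Delta_j\le\mu_{j+1}+\dots+\mu_h.
\end{equation}

\emph{Choice of $Y$.}
We claim that no $\Delta_j$ vanishes for all $Y\in e+\fg(\le0)$.
For $Y=e$, the matrix $W^e=(W_{ij})$ is block diagonal. It has an invertible block of size $1$ for each even part, and an invertible antidiagonal block of size $2$ for each pair.
This proves the claim unless $(V_j,V_{j+1})$ is a pair.
In that case take $Y=e+\langle\cdot,v_{j+1}\rangle v_{j+1}$. The other blocks do not change, and now $W_{jj}=W^e_{j,j+1}W^e_{j+1,j}\ne0$.

Since $\Omega$ is open, its intersection with $e+\fg(\le0)$ is Zariski dense in this affine space.
So we can fix $Y$ in the intersection with all $\Delta_j\ne0$.
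After conjugating $Y$, the triple and the $v_i$ simultaneously, we may assume that $Y\in X+\fg_{x,1}$.

Let $\Phi_j\in\fo[u]$ be a scalar multiple of $\Delta_j$ with non-zero reduction $f_j$, and take $\Phi_0$ monic.
By \eqref{eq:degree} the $f_j$ satisfy the degree bounds, and $f_h$ is constant.
The operator $Y^2/\varpi$ preserves each $L_i$ and acts as $u$ on $L_i/L_{i+1}\cong k[u]/(P)$.
So $\Phi_0^2=\det(u-Y^2/\varpi)$ is integral with reduction $P^2$. Hence the monic polynomial $\Phi_0$ is indeed integral, and $f_0=P$.

\emph{The condition for $j=0$.}
Rescale $v_1$ so that $v_1=X^i(a,b)$, with $i\in\{0,1\}$ and $(a,b)\in L_0\setminus L_1$.
The reduction $\bar a\in k[u]/(P)$ is then non-zero.
The operator $Y^{2l+1}-X^{2l+1}$ maps $L_i$ into $L_{i+2l+2}$. So \eqref{eq:Xform} and \eqref{eq:lattices} give
$$\langle Y^{2l+1}v_1,v_1\rangle\equiv(-1)^i\varpi^{i+l}\res(\tilde\theta u^{i+l}a^2)\pmod{\fp^{i+l+1}}.$$
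By \eqref{eq:res} and \eqref{eq:W}, the series $(-1)^i\varpi^{1-i}W_{11}$ lies in $\fo[[u^{-1}]]$ and reduces to $g/P$, where $g$ is the remainder of $\theta u^i\bar a^2$ modulo $P$.
As $P$ is squarefree, $g\ne0$.
Since $\Delta_1=\Delta_0W_{11}$, it follows that $f_1\in k^\times g$.
So $\chi_z(\theta f_1)\ne-1$ for every neutral prime $z$ dividing $P$.

\emph{The condition for $1\le j<h$.}
Apply the Desnanot--Jacobi identity to the last two rows and columns of $(W_{ab})_{a,b\le j+1}$, and multiply by $\det(t-Y)^2$. This gives
$$\Delta_{j-1}\Delta_{j+1}=\Delta_j\Delta'-Q(t)Q(-t)$$
with $\Delta'\in F[u]$ and $Q\in F[t]$.
Write $Q=A(u)+tB(u)$, so that $Q(t)Q(-t)=A^2-\varpi uB^2$.

Let $z$ be a neutral prime dividing $f_j$ exactly once. We may assume that $z\nmid f_{j-1}f_{j+1}$.
Let $F_z/F$ be the unramified extension with residue field $k_z=k[u]/(z)$.
By Hensel's lemma, $\Phi_j$ has a root $\zeta\in F_z$ that lifts the class of $u$. Then
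$$c\,\Phi_{j-1}(\zeta)\Phi_{j+1}(\zeta)=A(\zeta)^2-\varpi\zeta B(\zeta)^2\quad\text{for some }c\in F^\times.$$
Apply the homomorphism $F_z^\times\to k_z^\times$ which sends $\varpi$ to $1$ and each unit to its reduction.
The two terms on the right, when both are non-zero, have valuations of different parity. So the image of the right side is a square, or $-u$ times a square.
Since $z$ is neutral, $u$ and all elements of $k^\times$ are squares in $k_z$.
Hence $\chi_z(f_{j-1}f_{j+1})=1$.
\end{proof}

\subsection{The lower bound}
Let $P_0,\dots,P_h$ be a strict ladder of shape $\nu$. Choose monic lifts $\tilde P_j\in\fo[u]$, with $\tilde P_0=\tilde P$.

\begin{lemma}\label{lem:realise}
Let $0\le j<h$ and $c\in F^\times$.
There exist a symplectic space $V^{(j)}$, a nilpotent element $e\in\mathfrak{sp}(V^{(j)})$ of type $(\nu_{j+1},\dots,\nu_h)$, an element $Y\in e+\mathfrak{sp}(V^{(j)})(\le0)$ and a vector $v\in V^{(j)}$ such that
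$$W_{Y,v}=c\,\tilde P_{j+1}/\tilde P_j .$$
\end{lemma}

\begin{proof}
Write $\tilde P_j=A\tilde P_{j+1}+B$ with $\deg B<\deg P_{j+1}$. As a polynomial in $t$, $A$ is even of degree $\nu_{j+1}$.
Let $V'$ be a symplectic space of dimension $\nu_{j+1}$, with a regular nilpotent element $e'$ and a lowest weight vector $v$.
Kostant's section \cite{Kos} lies in $e'+\mathfrak{sp}(V')(\le0)$, and it contains an element $Y'$ whose characteristic polynomial is a scalar multiple of $A$.
Comparing weights shows that $W_{Y',v}$ has degree exactly $-\nu_{j+1}$ in $t$. So the polynomial $AW_{Y',v}$ is a non-zero constant.
After rescaling the form on $V'$ we have $W':=W_{Y',v}=c/A$.
This proves the lemma for $j=h-1$.

For $j<h-1$ we use descending induction.
By definition \ref{def:ladder}.(2b) and Hensel's lemma, there are $c'\in F^\times$ and $g\in F[u]$ with
$$-c^{-1}B\equiv-c^{-1}\tilde P_j\equiv c'g^2\tilde P_{j+2}\pmod{\tilde P_{j+1}}.$$
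Let $V'',e'',Y'',v''$ be the objects given by the lemma for $j+1$ and $c'$, and put $w=g(Y''^2/\varpi)v''$.
The operator $Y''^2$ is self-adjoint. So by \eqref{eq:W}, $W'':=W_{Y'',w}$ consists of the terms of negative degree of $g^2W_{Y'',v''}$. That is,
$$W''=-c^{-1}B/\tilde P_{j+1}.$$

On the orthogonal sum $V^{(j)}=V'\oplus V''$ put
$$e=e'+e'',\qquad Y=Y'+Y''+\langle\cdot,v\rangle w+\langle\cdot,w\rangle v.$$
The sum of the last two terms lies in $\mathfrak{sp}(V^{(j)})$, and its weights are at most $(1-\nu_{j+1})+(\nu_{j+2}-1)\le0$.
So $Y\in e+\mathfrak{sp}(V^{(j)})(\le0)$.

Let $y=(t-Y)^{-1}v$, $\alpha=\langle y,v\rangle$ and $\beta=\langle y,w\rangle$.
The components of $(t-Y)y=v$ in $V'$ and $V''$ give $\alpha=(1+\beta)W'$ and $\beta=\alpha W''$. Therefore
\[
W_{Y,v}=\alpha=\frac1{1/W'-W''}=\frac c{A+B/\tilde P_{j+1}}=\frac{c\,\tilde P_{j+1}}{\tilde P_j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:ladder}.(2)]
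By definition \ref{def:ladder}.(2b) for $j=0$ and Hensel's lemma, $\tilde\theta g^2=c\tilde P_1$ in $R$ for some $g\in R$ and $c\in\fo^\times$.
Put $v_0=(g,0)\in V$. By \eqref{eq:res}, \eqref{eq:Xform} and \eqref{eq:W},
$$W_{X,v_0}=\varpi^{-1}c\,\tilde P_1/\tilde P_0.$$
Lemma \ref{lem:realise} gives $V^{(0)},e,Y,v$ with $e$ of type $\nu$ and $W_{Y,v}=W_{X,v_0}$.

This fraction is in lowest terms, and its denominator has degree $2n$ in $t$.
The denominator divides the minimal polynomial of $X$ on $v_0$, and that of $Y$ on $v$. So both vectors are cyclic, and $X$ and $Y$ have the same characteristic polynomial.
Hence $Y^av\mapsto X^av_0$, for $a\ge0$, defines an isomorphism $V^{(0)}\to V$ which carries $Y$ to $X$.
It is an isometry, because $\langle Y^av,Y^bv\rangle=(-1)^b\langle Y^{a+b}v,v\rangle$ is determined by $W_{Y,v}$.

Thus $X\in e+\fg(\le0)$ for some $e$ of type $\nu$, and proposition \ref{prop:cone} applies.
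\end{proof}

\section{The wave front set of epipelagic representations}

\subsection{Main theorem}\label{sec:main}

\begin{proof}[Proof of theorem \ref{thm:A}]
\emph{Step 1: the partitions.}
To a partition $\lambda$ of $m$ with at most $r$ parts, attach the sequence $a(\lambda)$ of length $r-1$ with entries $a_j=\lambda_{j+1}+\dots+\lambda_r<m$.
For $1\le l\le r-2$, let $a^{(l)}$ be the sequence $(0,\dots,0,m)$ of length $l$.
Let $\mathcal E$ be the set of all these sequences, and write $l(a)$ for the length of $a\in\mathcal E$.
Let $\mathcal E_{\mathcal A}\subset\mathcal E$ consist of the $a(\lambda)$ with $\lambda\in\mathcal A$, together with all the $a^{(l)}$.

In step 2 we will choose integers $N_0,\dots,N_{r-1}$, independent of $\mathcal A$, with
\begin{equation}\label{eq:N}
N_j>2(N_{j+1}+m)\quad(0\le j<r),\qquad\text{where }N_r=0.
\end{equation}
Put $n=N_0+m$ and $\Lambda_j=N_{j-1}-N_j$ for $1\le j\le r$. For $a\in\mathcal E$ put
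$$d_0(a)=n,\qquad d_j(a)=N_j+a_j\ \ (1\le j\le l(a)),\qquad d_j(a)=0\ \ (j>l(a)).$$
By \eqref{eq:N}, the numbers $2(d_{j-1}(a)-d_j(a))$ form a partition $\nu(a)$ of $2n$ with $l(a)+1$ parts.
We have $\nu(a(\lambda))=2(\Lambda+\lambda)$, and we define $\kappa^{l+1}=\nu(a^{(l)})$.
For a partition $\mu$ of $2n$,
\begin{equation}\label{eq:dom}
\mu\le\nu(a)\iff\tfrac12(\mu_{j+1}+\mu_{j+2}+\cdots)\ge d_j(a)\quad\text{for }1\le j\le l(a).
\end{equation}

The $\nu(a)$ with $a\in\mathcal E_{\mathcal A}$ form an antichain.
For two sequences of length $r-1$ this is the hypothesis on $\mathcal A$.
If $l(a)>l$, then $d_l(a^{(l)})>d_l(a)$ and $d_{l+1}(a^{(l)})<d_{l+1}(a)$, so $\nu(a^{(l)})$ and $\nu(a)$ are incomparable.

\emph{Step 2: the datum.}
For $a\in\mathcal E$ and $1\le j\le l(a)$ we construct a monic squarefree polynomial $P^a_j$ of degree $d_j(a)$. Put $P^a_{l(a)+1}=1$. We require that
\begin{enumerate}
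\item[(i)] all the $P_j^a$ are pairwise coprime and prime to $u$;
\item[(ii)] $P^a_j\equiv P^a_{j+2}\pmod{P^a_{j+1}}$ for $1\le j<l(a)$;
\item[(iii)] for $1\le j<l(a)$, the prime factors of $P^a_j$ include a test set $Z^a_j$ for $(P^a_{j+1};N_{j+1}+m)$, all of whose members have degree greater than $m$.
\end{enumerate}
Fix an integer $C>2m$ such that $3^{5d/6}\ge2d\,|\mathcal E|$ for all $d\ge C$.
We treat $j=r-1,\dots,1$ in turn. At each moment $B$ denotes the product of $u$ and all the primes chosen so far.

At stage $j$, first choose the sets $Z^a_j$ with $l(a)>j$, one at a time, by lemma \ref{lem:test} with the current $B$ and some $\ell>m$.
Put $Z^a_j=\emptyset$ if $l(a)=j$.
Then set $N_j=7\deg B+C$. For each $a$ with $l(a)\ge j$ let
$$P^a_j=w^a_j\prod_{z\in Z^a_j}z,$$
where $w^a_j$ is a prime whose degree makes $\deg P^a_j=d_j(a)$.
This degree is at least $6\deg B+C$, so $w^a_j\nmid B$.
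If $l(a)>j$, then (ii) prescribes an invertible class for $w^a_j$ modulo $P^a_{j+1}$. If $l(a)=j$, take the class of $1$ modulo $u$.
By lemma \ref{lem:dirichlet} there are at least $|\mathcal E|$ choices for each $w^a_j$, so we can take them all distinct.
This gives (i)--(iii), and nothing so far depends on $\mathcal A$.

By (i), the $P^a_1$ with $a\in\mathcal E_{\mathcal A}$ are independent.
Use lemma \ref{lem:test} to choose a test set $Z_0$ for $((P^a_1)_{a\in\mathcal E_{\mathcal A}};N_1+m)$, disjoint from all earlier primes.
Let $b$ be the largest value of $\deg B$ after this choice, as $\mathcal A$ varies.
Choose $N_0\in\{7b+C,7b+C+1\}$ so that $n$ is odd. Then \eqref{eq:N} holds.
By the Chinese remainder theorem and lemma \ref{lem:dirichlet}, there is a prime $w$ such that
$$P=w\prod_{z\in Z_0}z\quad\text{has degree }n,\qquad P\equiv P^a_2\pmod{P^a_1}\quad\text{for all }a\in\mathcal E_{\mathcal A}.$$
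The degree of $w$ is odd and greater than $b$.
Let $\theta$ be any one of the $P^a_1$ with $a\in\mathcal E_{\mathcal A}$.
Then $(P,\theta)$ is a datum, and $\chi_z(\theta)=-1$ for all $z\in Z_0$.
With $P^a_0=P$, congruence (ii) also holds for $j=0$ and $a\in\mathcal E_{\mathcal A}$.

We now bound $n$. The implied constants depend only on $m$ and $r$.
After stage $r-1$ we have $\deg B=O(1)$.
If $\ell$ is bounded, each of the remaining $r-1$ stages multiplies $\deg B$ by $O(\log q)$.
By induction, for $q$ large in terms of $m$ and $r$, the value $\ell=2m$ satisfies \eqref{eq:ell} at every stage, and $n=O((\log q)^{r-1})$.
The finitely many other values of $q$ only affect the constant.

\emph{Step 3: the lower bound.}
Let $a\in\mathcal E_{\mathcal A}$. We claim that $P,P^a_1,\dots,P^a_{l(a)},1$ is a strict ladder.
For $j\ge1$, condition (2b) of definition \ref{def:ladder} follows from (i) and (ii).
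For $j=0$, we have $\chi_z(c\theta P^a_1)=1$ for all $z\in Z_0$ and all $c\in k^\times$. Since $\deg w$ is odd, we can choose $c$ so that also $\chi_w(c\theta P^a_1)=1$.

The shape of this ladder is $\nu(a)$. By theorem \ref{thm:ladder}.(2), $\nu(a)$ is dominated by a member of $\WF(\pi)$.

\emph{Step 4: the upper bound.}
Suppose, for a contradiction, that $\mu\in\WF(\pi)$ is not dominated by $\nu(a)$ for any $a\in\mathcal E_{\mathcal A}$.
Put $b_j=\frac12(\mu_{j+1}+\mu_{j+2}+\cdots)$.
By theorem \ref{thm:ladder}.(1) there is a weak ladder $f_0,\dots,f_h$ with $\deg f_j\le b_j$.
We will find $a\in\mathcal E_{\mathcal A}$ such that, for all $0\le j\le l(a)$,
\begin{equation}\label{eq:follow}
j\le h\quad\text{and}\quad f_j=P^a_jg_j\ \text{ for a polynomial }g_j\in\mathcal S\text{ of degree at most }m.
\end{equation}
Note that \eqref{eq:follow} gives $b_j\ge d_j(a)$. So this will contradict \eqref{eq:dom}.

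Since $\mu\not\le\nu(a^{(1)})$, we have $\deg f_1\le b_1<N_1+m$.
The ladder condition for $j=0$ gives $\chi_z(f_1)\ne1$ for all $z\in Z_0$.
So $f_1$ is equivalent to an odd product of the $P^a_1$, and this product divides $f_1$.
As $3N_1>N_1+m$, the product has a single factor $P^a_1$.
This defines $a$ and proves \eqref{eq:follow} for $j=0,1$.

Suppose that \eqref{eq:follow} holds up to some $j$ with $1\le j<l(a)$.
Then $f_j$ is not constant, so $j<h$. We also have
$$b_{j+1}<N_{j+1}+m.$$
Otherwise, as $b_i\ge d_i(a)\ge N_i$ for $1\le i\le j$, we would get $\mu\le\nu(a^{(j+1)})$ if $j+1\le r-2$, and $\mu\le\nu(a)$ if $j+1=r-1$.

Let $z\in Z^a_j$. Since $\deg z>m$, it divides neither $g_j$ nor $g_{j-1}$.
So $z$ divides $f_j$ exactly once, and by (ii) and (iii)
$$\chi_z(f_{j-1})=\chi_z(P^a_{j-1})=\chi_z(P^a_{j+1})=-1.$$
The ladder condition now gives $\chi_z(f_{j+1})\ne1$.
As $Z^a_j$ is a test set, $f_{j+1}\sim P^a_{j+1}$.
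Hence $g_{j+1}=f_{j+1}/P^a_{j+1}$ is a polynomial in $\mathcal S$, and its degree is at most $b_{j+1}-N_{j+1}<m$.
This completes the induction.

By steps 3 and 4, each of the two antichains $\WF(\pi)$ and $\{\nu(a):a\in\mathcal E_{\mathcal A}\}$ is dominated by the other. So they are equal.
\end{proof}

\begin{remark}\label{rem:threshold}
If $n\ge2$ and $q\ge4^{n+1}n^2$, then for every datum of degree $n$ the wave front set is $\{(2n)\}$ or $\{(2n-2,2)\}$. So in theorem \ref{thm:A} the rank must grow at least like $\log q$.

To see this, let $\chi$ be the quadratic character of $k$. For $\xi\in k$ we have $\chi_z(u-\xi)=\chi((-1)^{\deg z}z(\xi))$.
Apply Weil's bound over $k$ to the prime factors of $P$, as in \eqref{eq:weil}. It gives at least $2^{-n}q-nq^{1/2}-n>0$ elements $\xi$ with $\chi_z(u-\xi)=\chi_z(\theta)$ for all $z\mid P$.
For such a $\xi$, the sequence $P,u-\xi,1$ is a strict ladder, and its shape is the subregular orbit.
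\end{remark}

\subsection{Binary codes}\label{sec:codes}

\begin{proof}[Proof of theorem \ref{thm:B}]
Choose distinct primes $y_1,\dots,y_N\ne u$ of a common degree $a$, with $a$ as small as possible. They can be found by enumeration in polynomial time.
Put $M=uy_1\cdots y_N$, and $Q_c=\prod_{c_i=1}y_i$ for $c\in\mathbb F_2^N$.
Let $c^1,\dots,c^s$ be an affine basis of $C$.
Since $0\notin C$, these vectors are linearly independent, and $C$ consists of the sums of an odd number of them.
So $Q_{c^1},\dots,Q_{c^s}$ are independent, and up to equivalence their odd products are the $Q_c$ with $c\in C$.

Apply lemma \ref{lem:test} with $D=aN$, with $B=MQ_{c^1}\cdots Q_{c^s}$, and with the least even $\ell\ge6\deg M$ that satisfies \eqref{eq:ell}. This $\ell$ is polynomially bounded in $N$.
Let $Z$ be the resulting random set of primes.
Choose a prime $w$ of odd degree $6\deg M+1$ such that
$$P=w\prod_{z\in Z}z\equiv1\pmod M,$$
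and put $\theta=Q_{c^1}$. The algorithm returns $a$ and the datum $(P,\theta)$.

We check that $\mathcal Z$ can be sampled in expected polynomial time.
For a prime $z$ of even degree and a prime $y\neq z$, quadratic reciprocity \cite[Chapter 3]{Ros} gives $\chi_z(y)=\chi_y(z)$.
So $\mathcal Z$ consists of the primes of degree $\ell$ in certain invertible classes modulo $M$. These classes are cut out by $\chi_u(z)=1$ and by a consistent system of affine equations over $\mathbb F_2$ in the signs $\chi_{y_i}(z)$.
Choose a uniform solution of this system, and then uniform residues with these signs. Next choose a uniform monic polynomial of degree $\ell$ in the resulting class, and start again if it is reducible.
The result is uniform on $\mathcal Z$. By lemma \ref{lem:dirichlet}, each attempt succeeds with probability at least $1/(2\ell)$.
The prime $w$ is found by random trials in the same way.

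With probability at least $8/9$, $Z$ is a test set. Suppose that it is, and let $\pi\in\Pi(P,\theta)$.
For $c\in C$, the sequence $P,Q_c,1$ is a strict ladder, exactly as in step 3 above.
So $\nu=(2n-2a\wt(C),2a\wt(C))$ is dominated by a member of $\WF(\pi)$.

On the other hand, every weak ladder has $\chi_z(f_1)\ne1$ for all $z\in Z$.
So either $\deg f_1>aN$, or $f_1$ is divisible by some $Q_c$ with $c\in C$. In both cases $\deg f_1\ge a\wt(C)$.
By theorem \ref{thm:ladder}.(1), every $\mu\in\WF(\pi)$ has $\mu_1\le\nu_1$, and hence $\mu\le\nu$.

Thus $\WF(\pi)=\{\nu\}$. By \eqref{eq:dim}, the Gelfand--Kirillov dimension is $n^2-a\wt(C)$.
Either invariant determines $\wt(C)$, so the last assertion follows from \cite{BMT}.
\end{proof}

\section{The wave front set of depth $0$ representations}\label{sec:depth0}

\subsection{Preliminaries}
In this section and the next, $p$ is large in terms of $n$ and the ramification index of $F/\mathbb Q_p$, so that the results of \cite{BM,Lus92,Oka} apply.

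Let $x_0,\dots,x_n$ be the vertices of the standard alcove, numbered so that $\underline G_{x_a}=\Sp_{2a}(k)\times\Sp_{2n-2a}(k)$.
Let $\mathcal R$ be the direct sum, over $a\ge0$, of the Grothendieck groups of representations of $\Sp_{2a}(k)$.
For a representation $\pi$ of finite length put
$$[\pi]=\sum_{a=0}^n\pi^{G_{x_a,0^+}}\in\mathcal R\otimes\mathcal R.$$
This is additive in $\pi$.
An irreducible representation $\rho$ of $\Sp_{2a}(k)$ has a Kawanaka wave front orbit \cite[Theorem 11.2]{Lus92}, whose Jordan type we denote by $\mathrm{K}(\rho)$.
For $\pi$ irreducible of depth $0$, the theorem of Barbasch and Moy \cite[\S5.1]{BM}, in the form \cite[Corollary 0.2]{Oka}, reads
\begin{equation}\label{eq:BM}
\WF(\pi)=\max\{\mathrm K(\rho)\cup\mathrm K(\rho'):\rho\boxtimes\rho'\text{ occurs in }[\pi]\}.
\end{equation}

\begin{definition}
Fix characters $\omega_1,\dots,\omega_M$ of the finite unitary group $\mathrm U_1(q)$ such that the $2M$ characters $\omega_i^{\pm1}$ are distinct. This is possible when $q>2M$.
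\begin{enumerate}
\item A \emph{staircase} is a partition $\delta_s=(s,s-1,\dots,1)$ with $s\ge0$. There are exactly two ways to add a domino to a staircase: in the first row, or in the first column.
\item For a partition $\alpha$, let $\eta_\alpha$ be the unipotent character of $\mathrm U_{|\alpha|}(q)$ whose Kawanaka wave front orbit has type $\alpha$. Its usual label is the transpose of $\alpha$.
\item Let $\bal=(\alpha^1,\dots,\alpha^M)$ be a tuple of partitions of total size $a$, and put $\Sigma\bal=\alpha^1+\dots+\alpha^M$. Let $\rho(\bal)$ be the Lusztig induction of $\boxtimes_i(\omega_i\circ\det)\eta_{\alpha^i}$ from the twisted Levi subgroup $\prod_i\mathrm U_{|\alpha^i|}(q)$ to $\Sp_{2a}(k)$, with the sign that makes its degree positive.
\item Let $\tau_i$ be the cuspidal representation of $\GL_2(k)$ attached to the regular character $y\mapsto\omega_i(y^{1-q})$ of $\mathbb F_{q^2}^\times$. Let $R_i:\mathcal R\to\mathcal R$ send $\rho$ to the Harish-Chandra induction of $\tau_i\boxtimes\rho$.
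\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:finite}
$\hphantom{ }$
\begin{enumerate}
\item The $\rho(\bal)$ are irreducible and pairwise distinct. If every $\alpha^i$ is a staircase, then $\rho(\bal)$ is cuspidal.
\item $R_i\rho(\bal)=\sum\rho(\bal')$, where $\bal'$ runs over the tuples obtained by adding a domino to $\alpha^i$. If $\alpha^i=\delta_s$, then the degrees of the two terms have ratio $q^{2s+1}$.
\item $\mathrm K(\rho(\bal))=2\Sigma\bal$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of the $\omega_i$, the semisimple parameter of $\boxtimes_i(\omega_i\circ\det)$ has centraliser equal to the dual of the twisted Levi subgroup.
So Lusztig induction is, up to sign, a bijection between the corresponding Lusztig series.
It preserves cuspidality, because the twisted Levi subgroup has anisotropic centre.
The cuspidal unipotent characters of unitary groups are the $\eta_{\delta_s}$. This gives (1). See \cite{Lus77} and \cite[Chapters 3 and 4]{GM} for these facts.

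The Harish-Chandra induction of $1\boxtimes\eta_\alpha$ from $\GL_1(q^2)\times\mathrm U_{|\alpha|}(q)$ is the sum of the $\eta_{\alpha'}$, where $\alpha'$ is obtained from $\alpha$ by adding a domino. For $\alpha=\delta_s$ the Hecke algebra parameter is $q^{2s+1}$ (loc.\ cit.).
So (2) follows from the transitivity of Lusztig induction.

By \cite[\S\S10--11]{Lus92}, the Springer representation of $\mathrm K(\rho(\bal))$ is the truncated induction of that of the orbit $(\alpha^1,\dots,\alpha^M)$.
By \cite{LS}, $\mathrm K(\rho(\bal))$ is therefore induced from this orbit of the Levi subgroup $\prod_i\GL_{|\alpha^i|}$.
Induction to $\GL_a$ gives $\Sigma\bal$, and induction from $\GL_a$ to $\Sp_{2a}$ doubles each part \cite[Chapter 7]{CM}.
\end{proof}

Let $\tilde\tau_i$ denote an irreducible supercuspidal representation of $\GL_2(F)$ of depth $0$ that contains $\tau_i$. It is unique up to an unramified twist.
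We write $\times$ and $\rtimes$ for normalised parabolic induction.

\begin{lemma}\label{lem:mackey}
For a representation $\pi'$ of $\Sp_{2n-4}(F)$ of finite length,
$$[\tilde\tau_i\rtimes\pi']=(R_i\otimes1+1\otimes R_i)[\pi'].$$
\end{lemma}

\begin{proof}
Let $L=\GL_2(F)\times\Sp_{2n-4}(F)$, and identify the vertices of the standard apartment with $(\frac12\mathbb Z)^n$.
By Mackey's formula, $[\tilde\tau_i\rtimes\pi']$ is a sum over such vertices $y=(y_1,y_2,y')$, taken up to $L$-conjugacy.
The term for $y$ is the Harish-Chandra induction of $(\tilde\tau_i\boxtimes\pi')^{L_{y,0^+}}$ from $\underline L_y$ to $\underline G_y$.

Since $\tau_i$ is cuspidal, this term vanishes unless $y_1\equiv y_2\pmod{\mathbb Z}$.
We may then take $y'$ to be a vertex of the standard alcove and $y_1=y_2\in\{0,\frac12\}$. The invariants of $\tilde\tau_i$ are $\tau_i$.
The two values of $y_1$ place $\GL_2(k)$ in the two factors of $\underline G_y$.
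\end{proof}

\subsection{Prescribing parahoric restrictions}
Let $\bal$ and $\bbe$ be $M$-tuples of staircases, and let $1\le N\le M$.
For each $i\le N$, choose one of the two dominoes that can be added to $\alpha^i$, and one of the two that can be added to $\beta^i$.
For $S\subset\{1,\dots,N\}$, let $\bal_S$ be obtained by adding the chosen domino to $\alpha^i$ for each $i\in S$. Let $\bbe_S$ be obtained by adding the chosen domino to $\beta^i$ for each $i\le N$ not in $S$.
Put $n=|\Sigma\bal|+|\Sigma\bbe|+2N$.

\begin{theorem}\label{thm:depth0}
There is an irreducible representation $\pi$ of $\Sp_{2n}(F)$ of depth $0$ with $[\pi]=\sum_S\rho(\bal_S)\boxtimes\rho(\bbe_S)$. Consequently
$$\WF(\pi)=\max\{2(\Sigma\bal_S\cup\Sigma\bbe_S):S\subset\{1,\dots,N\}\}.$$
\end{theorem}

\begin{proof}
Let $\sigma$ be compactly induced from the cuspidal representation $\rho(\bal)\boxtimes\rho(\bbe)$ of a maximal parahoric subgroup of $\Sp_{2n-4N}(F)$.
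It is irreducible and supercuspidal, and $[\sigma]=\rho(\bal)\boxtimes\rho(\bbe)$ \cite{MP}.
Put $I=\tilde\tau_1\times\dots\times\tilde\tau_N\rtimes\sigma$. The twists of the $\tilde\tau_i$ will be fixed below.

By lemmas \ref{lem:finite} and \ref{lem:mackey}, $[I]$ is a sum of $4^N$ distinct terms.
In each term, for every $i\le N$, one domino has been added either to $\alpha^i$ or to $\beta^i$. We call it the $i$-th domino.
The \emph{side} of a term is the set of $i$ for which the $i$-th domino is added to $\alpha^i$.

We first show that every irreducible subquotient of $I$ has a term of each side $S$.
Order $1,\dots,N$ as $i_1,\dots,i_N$, with the elements of $S$ first. Consider the cuspidal representation
$$\varrho=\rho(\bal)\boxtimes\tau_{i_1}\boxtimes\dots\boxtimes\tau_{i_N}\boxtimes\rho(\bbe)$$
of the reductive quotient of a standard parahoric subgroup.
By \cite{MP,Mor99} it is a type for the inertial class of $\tilde\tau_1\boxtimes\dots\boxtimes\tilde\tau_N\boxtimes\sigma$, so it occurs in every irreducible subquotient of $I$.
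Frobenius reciprocity at the vertex $x_a$ with $a=|\Sigma\bal|+2|S|$ gives the claim.

Next fix $i$, and consider the type $\varrho_i=\rho(\bal)\boxtimes\tau_i\boxtimes\rho(\bbe)$ for the inertial class of $\tilde\tau_i\boxtimes\sigma$.
Its facet is an edge. The relative affine Weyl group is infinite dihedral, generated by the reflections in the two ends of this edge.
At each end, the Harish-Chandra induction of $\varrho_i$ has two constituents of different degrees, by lemma \ref{lem:finite}.(2).
So both reflections fix $\varrho_i$ and have parameter different from $1$.
By \cite[Theorem 7.12]{Mor93}, the Hecke algebra of $\varrho_i$ is then an Iwahori--Hecke algebra of the infinite dihedral group.
In other words, it is the free product of the two-dimensional endomorphism algebras of the two induced representations.

It follows that any choice of one constituent at each end defines a one-dimensional module.
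Take the constituents given by the chosen dominoes, and let $\pi_i$ be the corresponding irreducible representation.
Fix the twist of $\tilde\tau_i$ so that $\pi_i$ is a subquotient of $\tilde\tau_i\rtimes\sigma$.
Of the four terms of $[\tilde\tau_i\rtimes\sigma]$, exactly the two with chosen dominoes occur in $[\pi_i]$.

In the Grothendieck group, the order of the factors of $I$ does not matter. So
$$I=\Bigl(\prod_{j\ne i}\tilde\tau_j\Bigr)\rtimes\pi_i+\Bigl(\prod_{j\ne i}\tilde\tau_j\Bigr)\rtimes(\tilde\tau_i\rtimes\sigma-\pi_i),$$
and both summands are classes of representations.
By lemma \ref{lem:mackey}, the $i$-th domino is a chosen one in every term of the first summand, and in no term of the second.

Let $\pi$ be the irreducible subquotient of $I$ such that $[\pi]$ contains $\rho(\bal_\emptyset)\boxtimes\rho(\bbe_\emptyset)$.
For every $i$, it must be a subquotient of the first summand. So all dominoes in all terms of $[\pi]$ are chosen ones.
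The only such term with side $S$ is $\rho(\bal_S)\boxtimes\rho(\bbe_S)$, and every side occurs.
This gives the formula for $[\pi]$.
The formula for $\WF(\pi)$ follows from \eqref{eq:BM} and lemma \ref{lem:finite}.(3).
\end{proof}

\section{Examples}\label{sec:examples}

We now apply theorem \ref{thm:depth0}. Write $\varepsilon_j$ for the $j$-th unit vector.

\begin{proof}[Proof of theorem \ref{thm:C}]
(1) and (2). Let $N=1$ and $M=t+3$, and take
$$\bal=(\emptyset,\delta_1,\dots,\delta_1),\qquad\bbe=(\delta_t,\emptyset,\dots,\emptyset).$$
Choose the domino in the first column for $\alpha^1$, and the domino in the first row for $\beta^1$.
Then $n=t(t+3)/2+4$. The partitions $\Sigma\bal_S\cup\Sigma\bbe_S$ for $S=\emptyset$ and $S=\{1\}$ are
$$\lambda=(t+2,t+2,t-1,\dots,1)\quad\text{and}\quad\lambda'=(t+3,t,t-1,\dots,1,1).$$
We have $\lambda'-\lambda=\varepsilon_1-2\varepsilon_2+\varepsilon_{t+2}$. So they are incomparable, and $\WF(\pi)=\{2\lambda,2\lambda'\}$.
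By \eqref{eq:dim}, the dimensions differ by $1-6+(2t+3)=2t-2$.
For $t=1$ we get $n=6$, $2\lambda=(6,6)$ and $2\lambda'=(8,2,2)$.

(3). For $i\le N$ take $\alpha^i=\beta^i=\delta_{2i-2}$. For both, choose the domino in the first column, which adds $\varepsilon_{2i-1}+\varepsilon_{2i}$.
Choose the remaining staircases so that
$$\sum_{i>N}\beta^i=4(\delta_1+\dots+\delta_{2N}),\qquad\sum_{i>N}\alpha^i=\sum_{i>N}\beta^i+\sum_{j=1}^{2N}(-1)^{j-1}\varepsilon_j.$$
This is possible because $\varepsilon_j=\delta_j-2\delta_{j-1}+\delta_{j-2}$, where $\delta_{-1}=\emptyset$. Indeed, the alternating sum is then a combination of $\delta_1,\dots,\delta_{2N}$ with integer coefficients of absolute value at most $4$.
We have $n=O(N^3)$.

Write $\Sigma\bbe=(b_1,\dots,b_{2N})$, so that $\Sigma\bal=(b_1+1,b_2-1,\dots,b_{2N-1}+1,b_{2N}-1)$.
For every $S$, the parts of $\Sigma\bal_S\cup\Sigma\bbe_S$ in positions $4i-3,\dots,4i$ are
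$$\begin{cases}
(b_{2i-1}+2,\ b_{2i-1},\ b_{2i},\ b_{2i})&\text{if }i\in S,\\
(b_{2i-1}+1,\ b_{2i-1}+1,\ b_{2i}+1,\ b_{2i}-1)&\text{if }i\notin S.
\end{cases}$$
The two quadruples have the same sum.
Suppose that $i\in S\setminus S'$. Then the sum of the first $4i-3$ parts is larger for $S$, and the sum of the first $4i-1$ parts is larger for $S'$.
So the $2^N$ partitions are pairwise incomparable, and after doubling they are the members of $\WF(\pi)$.
\end{proof}

\end{document}
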